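# The directed landscape is stable: KPZ universality in a cone of directions for general random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a directed lattice model which is close enough to the directed landscape on a finite range of scales, and has exponential tails there, converges to the directed landscape. We deduce this convergence for random walks in i.i.d. space-time environments, directed polymers at any temperature, and last passage percolation. It holds in every fixed direction of an open cone, for every non-degenerate weight law with an exponential moment. No solvability is assumed, and no parameter is tuned with the system size.

## 1. Results

Attach to each $z\in\mathbb Z^2$ an independent copy $(\xi_z^0,\xi_z^1)$ of a pair of real random variables. A path steps from $z=(t,k)$ to $(t+1,k+i)$, $i\in\{0,1\}$, and collects the weight $\xi^i_z$. Let $F(s,k;t,l)$ be either the maximal weight of a path from $(s,k)$ to $(t,l)$, or $\log\sum e^{\text{weight}}$ over these paths.

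The case $\xi^0=\xi^1$ is last passage percolation (LPP) or the directed polymer. If $(\xi^0,\xi^1)=(\log\omega,\log(1-\omega))$, then $e^F$ is the quenched transition probability of a nearest-neighbour walk in a space-time random environment, with $k$ counting left steps.

Call the model **KPZ in direction $\rho$** if there are constants $\chi,\zeta>0$ and $\mu,\theta$ such that
$$\frac{F\big(\lfloor ns\rfloor,\lfloor \rho ns+\zeta n^{2/3}x\rfloor;\lfloor nt\rfloor,\lfloor \rho nt+\zeta n^{2/3}y\rfloor\big)-\mu n(t-s)-\theta n^{2/3}(y-x)}{\chi n^{1/3}}$$
converges in law to the directed landscape $\mathcal L(x,s;y,t)$, locally uniformly on $\{s<t\}$.

**Theorem 1.** Suppose that $\xi^0$ is not constant and that $Ee^{\lambda(|\xi^0|+|\xi^1|)}<\infty$ for some $\lambda>0$. Then there is $\rho_0>0$ such that the model is KPZ in every direction $\rho\in(0,\rho_0)$.

**Corollary 2.** Let $X_n$ be the nearest-neighbour walk whose right-step probabilities $\omega_{t,x}$ are i.i.d. and non-constant, with $E[(\omega(1-\omega))^{-\lambda}]<\infty$ for some $\lambda>0$. There is $v_0<1$ such that for each $v\in(v_0,1)$, with suitable constants $I(v)$ and $\chi(v)>0$,
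$$\frac{\log P^\omega(X_n\ge vn)+I(v)n}{\chi(v)n^{1/3}}\Longrightarrow \mathrm{TW}_{\rm GUE}.$$

**Theorem 3.** Fix $\rho\in(0,1)$ and $\lambda,C>0$. The exponential law has a weak neighbourhood such that LPP with any weight law in it satisfying $Ee^{\lambda|\xi|}\le C$ is KPZ in direction $\rho$.

**Previous work.** Parekh [P] proved that the KPZ equation describes general walks in random media at a crossover location in the tail. He conjectured that the directed landscape appears at all locations beyond it [P, §1.2].

In a fixed direction, Tracy–Widom or landscape limits were known only for solvable models, for example [J, BC, DOV, DV]. For general weights, all results we know let a parameter degenerate:

- The direction is $\rho=n^{a-1}$ with $a<3/7$. See [BS, BM, MZ] for LPP, [ABC] for polymers in a smaller range, and [GRSZ] for random walks.
- The inverse temperature is a negative power of $n$ [KQ, R].
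- The model is a vanishing perturbation of TASEP [QS, DZ].

In Theorems 1 and 3 both the law and the direction are fixed. Theorem 1 proves Parekh's conjecture for nearest-neighbour i.i.d. environments on an interval of velocities. We do not reach small velocities or his more general kernels, and $\rho_0$ is not explicit.

**Method.** Insert a thin layer of the model between two thick landscape layers. The two landscape profiles are locally Brownian, and the thin layer acts on them as a partially absorbing wall. We show that only four moments of this wall matter at large scales. The landscape has exactly four parameters, so these moments can be matched. What remains contracts.

Exchanging time layers is borrowed from [DZ], and our use of the Airy line ensemble is inspired by [SV]. The renormalization scheme is in the spirit of [BK], and the wall analysis in that of corrected diffusion approximations [S].

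## 2. A finite-size criterion

For a function $g$ and a kernel $\Lambda$ on $\mathbb R^2$, put
$$g\star\Lambda(y)=\sup_x\,(g(x)+\Lambda(x,y)),\qquad \langle g,\Lambda,\tilde g\rangle=\sup\,(g\star\Lambda+\tilde g).$$
Kernels are composed in the same way. A function is *supported* on a set if it is $-\infty$ elsewhere. Write $\mathcal L_{s,t}(x,y)=\mathcal L(x,s;y,t)$ and $\mathcal L_t=\mathcal L_{0,t}$.

### Known facts

**(L1)** [DOV] The landscape has independent increments and composes by $\star$. It is invariant under translations, $1{:}2{:}3$ scaling and the exchange of $x$ and $y$. It satisfies the quadrangle inequality. The variable $\mathcal L_t(x,y)+(x-y)^2/t$ has the law of $t^{1/3}\mathrm{TW}_{\rm GUE}$. For $0\le s<t\le1$,
$$\Big|\mathcal L_{s,t}(x,y)+\frac{(x-y)^2}{t-s}\Big|\le \mathcal C\,(t-s)^{1/3}\log^2\frac{4+|x|+|y|}{t-s},$$
where $\mathcal C$ has an exponential tail.

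**(L2)** [DOV; DV, Theorem 1.21 and Definition 1.22] Let $\mathcal A$ be the parabolic Airy line ensemble, and let $\mathcal A[\cdot\to\cdot]$ denote last passage across it. There is a coupling with $\mathcal L_1(0,\cdot)=\mathcal A_1$ such that, for $x>0$ and $x_k=(-\sqrt{k/2x},k)$,
$$\mathcal L_1(x,y)-\mathcal L_1(x,y')=\lim_k\big(\mathcal A[x_k\to(y,1)]-\mathcal A[x_k\to(y',1)]\big).$$
For $x<0$ the same holds in the reflected ensemble. The process $\mathcal L_1(x,y)+(x-y)^2$ is ergodic in $y$.

**(L3)** The ensemble $\mathcal A(x)+x^2$ is stationary, and $\mathcal A$ has the Brownian Gibbs property with variance 2 [CH]. The increments of $(\mathcal A_1,\mathcal A_2)$ on $[0,1]$ have a bounded density with respect to Brownian motion [D].

**(L4)** [DZ, Theorem 1.1] Suppose a continuous random field satisfies the reverse triangle inequality, has independent increments, and has the law of $\mathcal L$ from each fixed starting point. Then it is a directed landscape.

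**(L5)** [DOV, DV] Brownian and exponential LPP converge locally uniformly to $\mathcal L$, together with their geodesics, for any choice of the spatial direction.

### The criterion

A *normalized model* is a family of kernels, indexed by integers $s<t$,
$$L_{s,t}(x,y)=\mathsf a\,F\big(ms,\lfloor vs+\mathsf cx\rfloor;mt,\lfloor vt+\mathsf cy\rfloor\big)-\mu_0(t-s)-\theta_0(y-x).$$
Here $m\in\mathbb N$, $0<v<m$, $\mathsf a,\mathsf c>0$, and the weights have an exponential moment. Along a sequence of models we require $\mathsf a,v,\mathsf c,1/\mathsf c,\theta_0$ to be bounded. Counting intermediate sites gives
$$0\le (L_{s,t}-L_{s,u}\star L_{u,t})(x,y)\le C\log(2+t-s+|x-y|).\tag{2.1}$$

Let $\mathrm d(X,Y)=\sup|Ef(X)-Ef(Y)|$, over 1-Lipschitz $f:\mathbb R\to[0,1]$. Define
$$\|\Lambda-\Lambda'\|_{b,W}=\sup_{g,\tilde g}\ \mathrm d\big(b^{-1/3}\langle g,\Lambda,\tilde g\rangle,\ b^{-1/3}\langle g,\Lambda',\tilde g\rangle\big),$$
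where $g,\tilde g$ are bounded above and supported on a common interval of length $Wb^{2/3}$. Put $\hat L_n(x,y)=n^{-1/3}L_{0,n}(n^{2/3}x,n^{2/3}y)$.

**Theorem 4.** Let $L^{(j)}$ be normalized models such that

1. $\lim_{n}\limsup_j\|L^{(j)}_{0,n}-\mathcal L_n\|_{n,W}=0$ for every $W$;
2. $\limsup_n\limsup_j\Big(\sup_{x,y}Ee^{2\hat L^{(j)}_n(x,y)+20|x-y|}+\sup_{|x-y|\le2}Ee^{-\hat L^{(j)}_n(x,y)}\Big)<\infty.$

Then for every sufficiently large $j$, the $j$th model is KPZ in direction $v/m$.

### The induction on scales

For $p=(\alpha,\kappa,\theta,\mu)$ with $\alpha,\kappa\in[\frac12,2]$, put
$$P^p_t(x,y)=\alpha\mathcal L_{\kappa t}(x,y)+\theta(y-x)+\mu t.$$
We measure differences of parameters in the norm $|p|_b=|\alpha|+|\kappa|+|\theta|b^{1/3}+|\mu|b^{2/3}$.

The values of $P_b^p$ at displacements $0,\pm b^{2/3}$ are affine images of a Tracy–Widom variable, and their coefficients determine $p$ in a bi-Lipschitz way. These three values therefore already give
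$$\|P^p_b-P^{p'}_b\|_{b,2}\ge c\min(1,|p-p'|_b).\tag{2.2}$$

Scales are powers of 2. Scale $b$ is *$\varepsilon$-good with parameter $p_b$* if $\|L_{0,b}-P^{p_b}_b\|_{b,W}\le\varepsilon$ for $W=\exp\sqrt{\log(1/\varepsilon)}$.

We also track tails. Let $\tilde L_b$ be $\hat L_b$ with the rescaled linear terms of $p_b$ subtracted. Let $\psi_R(r)$ equal $r^2$ for $|r|\le R$ and $2R|r|-R^2$ otherwise. Fix a scale $n_0$, and write $R_b=(b/n_0)^{1/3}$ and $r=y-x$. Set
$$S_b=\sup_{x_0}\sum_{i\in\mathbb Z}E\exp\sup_{x,\,y-i\,\in[x_0,x_0+1]}\big[\tilde L_b(x,y)+0.99\,\psi_{R_b}(r)+|r|\big],$$
$$T_b=\sup_{|r|\le R_b}E\exp\big[-\tilde L_b(x,y)-1.01\,r^2+|r|\big].$$

**Proposition 5 (contraction).** There is $c_0\in(0,10^{-3})$ such that, given $C_0$ and $n_0$, the following holds for large $N$ and all scales $n\ge N^{1000}$. Suppose that parameters $p_b$, $n_0\le b\le n/2$, satisfy, with $p=p_{n/2}$:

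- (a) $|\alpha_b-1|,|\kappa_b-1|\le10^{-3}$, $\ |p-p_b|_b\le0.1$, and $S_b,T_b\le C_0$;
- (b) each $b\ge n/N$ is $N^{-1}$-good with parameter $p_b$, and $|p-p_b|_b\le N^{-1}\log N$.

Then scale $n$ is $N^{-1-c_0}$-good with some parameter.

Sections 3–7 prove this. Two simple lemmas let us iterate it.

**Lemma 6.** For each large $C_0$ there is $\varepsilon_0>0$ with the following property, for large $b$. Suppose that $S_b,T_b\le C_0$, that scale $8b$ is $\varepsilon_0$-good, that $|p_{8b}-p_b|_b\le0.1$, and that $|\alpha_{8b}-1|,|\kappa_{8b}-1|\le10^{-3}$. Then $S_{8b},T_{8b}\le C_0$.

*Proof.* Split the layer into eight layers. A displacement $r$ at scale $8b$ becomes displacements $r_i$ at scale $b$ with sum $4r$. Thus $\sum\psi_R(r_i)\ge2\psi_{2R}(r)$ and $\sum|r_i|\ge4|r|$.

So, along any path, twice the bracket in $S_{8b}$ is at most the sum of eight brackets of $S_b$, plus $C-1.6|r|$. Summing over the intermediate boxes, the $i$th exponential in $S_{8b}$ has second moment at most $CC_0^8e^{-1.6|i|}$. The straight path gives the same bound for $T_{8b}$.

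Hence large displacements contribute little, and the other terms are uniformly integrable. For small $\varepsilon_0$ they are bounded through the corresponding landscape quantities. By (L1), the total is at most an absolute constant. ∎

**Lemma 7.** Suppose that $b$ and $2b$ are $\varepsilon$-good, $b\ge\varepsilon^{-4}$, and $S_b,T_b\le C_0$. Then $|p_{2b}-p_b|_b\le C\varepsilon$ for small $\varepsilon$.

*Proof.* Consider the three values used in (2.2), at scale $2b$. By the tail bounds, their midpoints lie in the window of scale $b$, except with probability $O(\varepsilon)$. Replace the two halves in turn by $P_b^{p_b}$, and apply (2.1) and (2.2). ∎

**Starting the induction.** Assume the hypotheses of Theorem 4, and begin with $p_b=(1,1,0,0)$. Hypothesis 2 bounds $S_b$ and $T_b$ for $b=n_0,2n_0,4n_0$ by a constant $C_0$ that does not depend on the large scale $n_0$.

For $T_b$ this is immediate. For $S_b$, extend the best path between two boxes by one independent layer at each end, with fixed outer endpoints. Superadditivity and conditional Jensen bound $E\exp\sup\hat L_b$ over the $i$th pair of boxes by $CE\exp(3^{1/3}\hat L_{3b})\le Ce^{-6|i|}$. The rest of the bracket is at most $5|r|$.

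Choose $n_0$ for $\varepsilon_0$ by hypothesis 1. Then choose a small $\varepsilon_*$, a large $n_*\ge\varepsilon_*^{-1000}$, and finally a large $j$. In this way all scales in $[n_0,n_*]$ are $\varepsilon_0$-good, and those in $[\varepsilon_*n_*,n_*]$ are $\varepsilon_*$-good, with parameter $(1,1,0,0)$.

**Iterating.** Put $\varepsilon_n=\varepsilon_*(n/n_*)^{-c_0/2}$. We claim that for all $n>n_*$,
$$n\text{ is }\varepsilon_n\text{-good},\qquad |p_n-p_{n/2}|_{n/2}\le C\varepsilon_n,\qquad S_n,T_n\le C_0.\tag{2.3}$$
Suppose this holds below $n$. Since $|\cdot|_b$ increases with $b$, summing the parameter increments gives (a) and (b) with $1/N=\min(\varepsilon_*,\varepsilon_n^{1/(1+c_0)})$. Proposition 5, Lemma 7 and Lemma 6 then give the three claims in turn.

Section 8 deduces Theorem 4 from (2.3).

## 3. Regularity and locality

Until the end of Section 7 we work under the hypotheses of Proposition 5. Time, space and height are measured in units $n$, $n^{2/3}$ and $n^{1/3}$. We subtract the linear terms of $p$ from all kernels and write $P=P^p$. We write the proofs for $\alpha=\kappa=1$; other values change only constants and the Brownian variance.

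Put $\ell=\log N$ and $M=e^{\sqrt\ell}$. We use three conventions:

- $x\lesssim y$ means $x\le N^{o(1)}y$.
- *Tiny* means $O(N^{-k})$ for every $k$.
- *With overwhelming probability* (w.o.p.) means outside an event of tiny probability.

Times lie on a dyadic grid of mesh $b_*\asymp n^{-3/4}$. A *hybrid* $H$ is a $\star$-concatenation of boundedly many independent pieces. Each piece is the lattice model or some $P^{p'}$ with $|p'-p|_1\le10^{-3}$.

**Lemma 8.** Let $R=(n/n_0)^{1/3}$ and $\ell_b=(\ell+\log(1/b))^4$. W.o.p., for all $0\le s<t\le1$ and $\min(|x|,|y|)\le N$, with $b=t-s$,
$$-\ell_bb^{1/3}-1.01\frac{(y-x)^2}{b}\ \le\ H_{s,t}(x,y)\ \le\ \ell_bb^{1/3}-0.99\,b\,\psi_R\Big(\frac{y-x}b\Big).\tag{3.1}$$
The lower bound is asserted for $|y-x|\le Rb/2$.

*Proof.* Take first a dyadic lattice layer. Hypothesis (a), Markov's inequality and a union bound give both bounds, with $\ell_b$ replaced by $(\ell+\log(1/b)+\log(1+|x|))^3$, and with a spare term $0.9|x-y|b^{-1/3}$. The upper bound holds everywhere. The lower bound holds on grids of mesh comparable to $b^{2/3}$, and at all lattice points when $b\le2b_*$. For landscape layers use (L1).

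Now cut each piece of $[s,t]$ into dyadic layers. Use boundedly many of each thickness, with adjacent thicknesses comparable and the two extreme ones at most $2b_*$.

The upper bounds add up, by (2.1) and the convexity of $\psi_R$. The spare terms absorb the logarithms of distant intermediate points.

For the lower bound, follow the straight line and round it to the grid at each junction. The rounding errors telescope in the cross term of the quadratic cost, so they cost $O(b^{1/3})$. ∎

Consider a time interval of length $2b$, with endpoints $x,y$ at distance $d\le Rb$. By (3.1), a midpoint $z$ with
$$|z-\tfrac{x+y}2|>0.072\,d+3\ell_b^{1/2}b^{2/3}$$
loses at least $b^{1/3}$. No geodesic uses such a midpoint. At positive temperature, all such midpoints together have polymer probability at most $n^Ce^{-cn^{1/12}}$.

Write $\Delta_bb^{2/3}$ for the displacement of a remaining path over time $b$. Since $0.572\cdot2^{2/3}<0.91$, we get $\Delta_b\le0.91\Delta_{2b}+3\ell_b^{1/2}$. Repeated halving, inside a layer of thickness $t$, gives
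$$\Delta_b\le\ell_b+C(b/t)^{1/8}\Delta_t.\tag{3.2}$$
If $t$ is not dyadic, the first step uses (3.1) directly. Rerouting the last piece of the path shows that
$$\text{moving an endpoint by at most }b^{2/3}\text{ costs at most }C(\ell_b+\Delta_b^2)\,b^{1/3}.\tag{3.3}$$

Call $h$ *regular* if $|h(x)-h(y)|\le\ell^C|x-y|^{1/2}+M^C|x-y|+N^{-30}$.

**Lemma 9.** W.o.p., $H_{0,1}$ is regular in each variable on $[-M^3,M^3]$. If $g$ is regular, then w.o.p. $g\star H_{0,t}$ is regular on $[-N/2,N/2]$ for all $t\ge N^{-1}$, with a larger constant $C$.

*Proof.* In both cases (3.1) gives $\Delta_t\le\ell^C+M^Ct^{1/3}$ for optimal paths. Apply (3.2), (3.3) and the inequality $M^C\delta^{7/8}\le\delta^{1/2}+M^{C'}\delta$. For increments over distances larger than $t^{2/3}$, compare $g\star H_{0,t}$ with $g$. ∎

We apply this lemma only boundedly many times in succession. So there is a fixed $C_1$ such that every profile we meet is *tame* at each scale $b\in[N^{-20},M^{-C}]$. This means that, in the $1{:}2{:}3$ units of scale $b$,
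$$|h(x)-h(y)|\le\ell^{C_1}(1+|x-y|).$$

By (3.1), the optimal paths in all functionals below stay in $[-M^C,M^C]$ w.o.p. We restrict terminal profiles to such windows, and extend initial profiles regularly beyond them, without further comment.

Let $D$ be a large fixed power of $\ell$. A random kernel $\Lambda$ is *local at scale $b$* if, in the units of that scale:

- its law is invariant under diagonal translations;
- $\Lambda(x,y)=-\infty$ for $|x-y|>D$, and $|h\star\Lambda-h|\le D^2$ for tame $h$;
- $(\Lambda(\cdot,y))_{y\le z}$ and $(\Lambda(\cdot,y))_{y\ge z+D}$ are independent, for each $z$.

**Lemma 10.** Let $N^{-1}\le b\le M^{-C}$. A hybrid layer of thickness between $b$ and $3b$ has a *local version*. This is a local kernel that is finite exactly on a band $|x-y|\le D_0$, and there agrees with the layer to within $N^{-20}$ w.o.p., throughout our windows. For tame $h$, longer jumps are w.o.p. not optimal. For landscape layers this holds for every $b$, by scaling.

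*Proof.* The claim about jumps follows from (3.1), with $D_0=\ell^C$. For $|x-y|\le D_0$, (3.2) confines the relevant paths to within $D/10$ of $y$ at grid times. They are then confined at all times, because lattice paths are monotone.

Restrict paths to this strip, delete the longer jumps, and clip the values to $[-D,D]$. Distant strips use disjoint weights. Each landscape piece is first replaced, using (L5), by Brownian LPP at a sufficiently large scale, with its continuous coordinate as space.

To make a lattice piece translation invariant, place its sites at the points of an independent Poisson process of the same density. Set the kernel to zero on the band wherever the nearby counts are atypical. W.o.p. this moves sites by less than $N^{-100}$, which is harmless by (3.3). Independence at a distance survives, because the law of the weights is invariant under shifting the labels. ∎

Let $W_1$ be the $L^1$ distance between distribution functions. For local kernels, in their own units, put
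$$\mathsf d(\Lambda,\Lambda')=\sup W_1\big(\langle h,\Lambda,\tilde h\rangle,\langle h,\Lambda',\tilde h\rangle\big),$$
over tame $h$ and over $\tilde h$ supported on an interval of length $\sqrt M$. Both variables lie in a common interval of length $2D^2$. So local versions of layers $H,H'$ satisfy
$$\mathsf d(\Lambda,\Lambda')\lesssim\|H-H'\|_{b,M}+N^{-20}.\tag{3.4}$$

## 4. From short windows to long windows

**Lemma 11.** Let $\Lambda,\Lambda'$ be local at scale 1. Let $h$ be tame and let $\tilde h$ have bounded support. Let $\mathcal N$ count the unit intervals on which $h+\tilde h$ comes within $2D^2$ of its supremum. Then
$$W_1\big(\langle h,\Lambda,\tilde h\rangle,\langle h,\Lambda',\tilde h\rangle\big)\lesssim\mathcal N\,\big(\mathsf d(\Lambda,\Lambda')+\text{tiny}\big).$$

*Proof.* Cut the line into blocks of length $D$. For a level $\lambda$, let $E_i$ be the event that $h\star\Lambda+\tilde h>\lambda$ somewhere in block $i$. These events are one-dependent. Only levels within $D^2$ of $\sup(h+\tilde h)$ matter, and for these at most $2\mathcal N$ of the $E_i$ are nonempty.

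We use a classical identity for one-dependent sequences (compare [BDF]). Define upper triangular matrices
$$\mathsf A_{ij}=\mathbb P(\text{no }E_k\text{ occurs},\ i<k<j),\qquad \mathsf B_{ij}=(-1)^{j-i}\,\mathbb P(\text{all }E_k\text{ occur},\ i<k<j).$$
For $i\le k<j$, let $t_k$ be the probability that $E_{i+1},\dots,E_k$ fail and $E_{k+1},\dots,E_{j-1}$ occur. Put $t_{i-1}=t_j=0$. One-dependence gives $|\mathsf A_{ik}\mathsf B_{kj}|=t_{k-1}+t_k$, so $\mathsf{AB}=I$. With primes for $\Lambda'$,
$$\mathsf A-\mathsf A'=\mathsf A(\mathsf B'-\mathsf B)\mathsf A',\qquad \mathsf B-\mathsf B'=\mathsf B(\mathsf A'-\mathsf A)\mathsf B'.$$

All entries are bounded by 1. By the first identity, the two distribution functions differ at $\lambda$ by at most $\sum_{i,j}|\mathsf B_{ij}-\mathsf B'_{ij}|$. By the second, each term with $j-i\le10\ell^2$ has $\lambda$-integral $\lesssim\mathsf d$. Only $O(\ell^2\mathcal N)$ of these terms are nonzero.

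For the long runs, compare $\sum\mathbb P(E_i)$ and $\sum\mathbb P(E_i')$. They differ by more than 1 on a set of levels of measure at most $2\mathcal N\mathsf d$. At the other levels there are two cases:

- Both sums are at least $\ell^2$. Then both distribution functions are at most $e^{-\ell^2/2}$.
- Both sums are at most $\ell^2+1$. Then independence of alternate blocks and the AM–GM inequality give $|\mathsf B_{ij}|,|\mathsf B'_{ij}|\le2^{-(j-i)/3}$ for $j-i>10\ell^2$. ∎

## 5. Landscape profiles from arbitrary initial data

Let $W$ be an integer with $\ell\le W\le N$, and put $\mathcal I_i=[-W-i,W+i]$. Let $g$ be supported on a set $U\subset\mathcal I_0$ of at most $N^{50}$ rational points, and let $h=g\star\mathcal L_1$.

General data can be rounded to this form, changing $h$ by at most $N^{-18}$ w.o.p. After an arbitrarily small perturbation of $g$, each dyadic rational $z$ almost surely has a unique maximizer $u\in U$, called its *root*.

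Fix $u\in U$ and apply (L2) centred at $u$. Put
$$a=g(u)+\mathcal A_1(\cdot-u),\qquad \underline a=g(u)+\mathcal A_2(\cdot-u).$$
Let $\mathcal G_u$ be generated by the lower lines and by the top line outside $\mathcal I_2$. Given $\mathcal G_u$, the curve $a$ is a Brownian bridge on $\mathcal I_2$ conditioned to stay above $\underline a$.

By (L3), w.o.p. all of $a,\underline a,h$ oscillate by at most $\ell^2\sqrt\delta+CW\delta$ on intervals of length $\delta\ge N^{-20}$. We call this the *modulus bound*.

**Lemma 12.** There are $\mathcal G_u$-measurable functions $V^\pm\ge\underline a$ on $\mathcal I_2$ such that, for $y\in\mathcal I_2$ and with suprema over $\mathcal I_2$,
$$h(y)=a(y)+\max\Big\{0,\ \sup_{z\le y}(V^+-a)(z),\ \sup_{z\ge y}(V^--a)(z)\Big\}.\tag{5.1}$$
In the interior, $V^+-\underline a$ is nondecreasing and $V^--\underline a$ is nonincreasing. Raising $g(u)$ by $s$ replaces the $0$ in (5.1) by $s$.

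*Proof.* Translate $u$ to $0$, and let $w$ be the left end of the interval. For $x>0$ put $V_x(w)=\mathcal L_1(x,w)$. For $z>w$ put
$$V_x(z)=\mathcal L_1(x,w)+\limsup_k\big(\mathcal A[x_k\to(z,2)]-\mathcal A[x_k\to(w,1)]\big).$$
Decompose paths according to where they enter the top line. By (L2),
$$\mathcal L_1(x,y)=\mathcal A_1(y)+\sup_{w\le z\le y}(V_x-\mathcal A_1)(z).$$
The limit commutes with the supremum because $\mathcal A[x_k\to(z,2)]-\mathcal A_2(z)$ is nondecreasing and the lines are uniformly continuous.

By ergodicity, $\mathcal L_1(x,w)$ is determined by the increments of $\mathcal L_1(x,\cdot)$ to the left of $w$. Hence $V_x$ is $\mathcal G_u$-measurable. Let $V^+$ be the maximum of $\underline a$ and of $g(x)+V_x$ over $x\in U$, $x>0$. Define $V^-$ by reflection. ∎

In particular $V^\pm\le h$. Let $J_u$ be the interval where both suprema in (5.1) are negative. It is the set of points whose unique root is $u$.

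**Upward shifts.** Let $\varphi\ge0$ be piecewise linear with boundedly many pieces, vanishing at the ends of $\mathcal I_2$. Put
$$\Xi=C\sum_{\rm pieces}|{\rm rise}|\,\big(\ell^2\,{\rm length}^{-1/2}+W\big).$$
If $\Xi\le1$, then for every $[0,1]$-valued functional $\Phi$ of $a$ and $\mathcal G_u$,
$$E\,\Phi(a+\varphi)\le e^{\Xi}E\,\Phi(a)+\text{tiny}.\tag{5.2}$$
Indeed, an upward shift preserves the constraint $a>\underline a$, and the modulus bound controls the Cameron–Martin density.

For $i=1,2$, let $\phi_i$ be the trapezoid that equals 1 on $\mathcal I_{i-1}$ and vanishes outside $\mathcal I_i$.

**Lemma 13.**

- (a) Let $r\ge N^{-5}$ and $s=\ell^Cr$, and let $f$ be supported on $\mathcal I_0$. The expected number of intervals $[z,z+r^2]$, $z\in r^2\mathbb Z$, on which $h+f$ comes within $s$ of its supremum is at most $W^{C'}$.
- (b) $\mathbb P(J_u\cap\mathcal I_0\ne\emptyset)\le W^CE|J_u\cap\mathcal I_1|+\text{tiny}$. So these probabilities sum to at most $W^{C'}$.
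- (c) For $g,g'$ supported on $U$, the laws of the two profiles on $\mathcal I_0$ are within $W^C\|g-g'\|_\infty+\text{tiny}$ in total variation.

*Proof.* (a) We may assume that $r^2$ is dyadic, $r\le W^{-C}$ and $s\ge\ell^3r$. Suppose that $z\in J_u$ and that its interval is counted. Raise $a$ by a trapezoid of height $3s$ over the interval, with width $\ell^{C'}r^2$.

Then $z$ stays in $J_u$, and by (5.1) the profile does not increase outside the trapezoid. So the supremum of $h+f$ on the interval now exceeds its supremum outside the trapezoid. This can hold for only polylogarithmically many $z$ at once. Apply (5.2), and sum over $u$ and $z$.

(b) Let $y\in J_u$. Within distance $W^{-C'}$ of $y$, the modulus bound gives $V^\pm\le h\le a+\frac12W^{-C}$. After the shift $W^{-C}\phi_2$, this whole neighbourhood lies in $J_u$. Apply (5.2).

(c) Raise $g(u)$ by $s\le N^{-100}$. The profile on $\mathcal I_0$ changes only on the event $\Theta$ that $u$ is a root somewhere in $\mathcal I_0$ after the raise. Put
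$$k_0=\max\Big\{0,\sup_{z\le-W-1}(V^+-a),\sup_{z\ge W+1}(V^--a)\Big\},$$
$$k_1=\max\Big\{\sup_{[-W-1,-W]}(V^+-a),\sup_{[W,W+1]}(V^--a)\Big\}.$$
On $\Theta$ both are less than $s$.

The shifts $is\phi_2$, $0\le i\le W^{-C}/s$, preserve $\Theta$ and move the event $0<k_1<s$ to disjoint events. Hence $\mathbb P(\Theta,k_1>0)\le sW^C\mathbb P(\Theta)+\text{tiny}$.

On $\Theta\cap\{k_1\le0\}$, formula (5.1) shows that raising $g(u)$ has the same effect on $\mathcal I_0$ as the shift $(s-k_0)\phi_1$. This shift preserves $\Theta$, and $k_0$ does not depend on $a|_{\mathcal I_1}$. By (5.2) on $\mathcal I_1$, the total variation cost of the raise is at most $sW^C\mathbb P(\Theta)+\text{tiny}$.

Now pass from $g$, and from $g'$, to $\max(g,g')$ in such steps, one coordinate at a time. By (b), the cost of each step is at most $W^C$ times the expected increase of $\int_{\mathcal I_1}h$ in a further step at the same coordinate. These increases telescope. ∎

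Let $\tilde h$ be an independent profile of the same kind. Take $W=N^{o(1)}$, a dyadic $r^2$ with $N^{-5}\le r\le W^{-C}$, and $s=\ell^Cr$. Call $z$ *blocked* if, for its root $u$,
$$a(z)\le\max\{V^+(z+6r^2),\ V^-(z-6r^2)\}+s.$$
Call $z$ *near-maximal* if $h+\tilde h\le(h+\tilde h)(z)+s$ on $[z-1,z+1]$.

**Lemma 14.** The expected number of $z\in r^2\mathbb Z\cap\mathcal I_0$ that are both blocked and near-maximal is $\lesssim r^2$. If $r\le N^{-\gamma}$, it is $\lesssim r^2N^{-c}$ for some $c=c(\gamma)>0$.

*Proof.* By symmetry, consider only blocking by $V^+$.

*The expected number of blocked points is $\lesssim1$.* Let $\varphi_z$ be a trapezoid of width $\ell^{C'}r^2$, equal to 1 within distance $6r^2$ of $z$. If $z\in J_u$ is blocked, shift $a$ by $3s(\phi_2-\varphi_z)$. Afterwards the first point of $\mathcal I_1$ where $a-V^+\le2s$ lies in the support of $\varphi_z$, and $J_u$ still meets $\mathcal I_0$. Apply (5.2), sum over $z$, and use Lemma 13(b).

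*Each is near-maximal with probability $\lesssim r^2$.* Condition on $\mathcal G_u$, on $a(z)$ and on $z\in J_u$. This decides whether $z$ is blocked. The two sides of $a$ are then Brownian bridges conditioned on increasing events. By positive association [Pi], they dominate free bridges.

Since $h\ge a$, there is a two-sided Brownian motion $B$, independent of the conditioning, such that w.o.p.
$$h(z+x)-h(z)\ge B(x)-W^C|x|\qquad(|x|\le1).$$
The same holds for $\tilde h$, with an independent $\tilde B$. Near-maximality forces $B+\tilde B\le s+2W^C|x|$ on $[-1,1]$. This has probability $\lesssim r^2$.

*The extra factor.* Let $r\le N^{-\gamma}$, and consider the points $x_i=2^{-i}\in[r^{3/2},r]$. There are at least $c\gamma\ell$ of them. We have $h\ge V^+$, and $V^+-\underline a$ is nondecreasing. So a blocked near-maximal point also satisfies
$$\tilde B(x_i)+\underline a(z+x_i)-\underline a(z)\le\sqrt{x_i}\qquad\text{for all }i.\tag{5.3}$$

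By Gaussian estimates and (L3), outside probability $N^{-100}$ we have $\sum_iG(x_i)^2/x_i\le C\ell$ for each of three processes $G$. These are $B+\tilde B$, $\ \underline a(z+\cdot)-\underline a(z)$, and $\tilde B-B$, the last summed over even $i$ only. The exceptional probability survives a union bound over $u$ and $z$.

Condition also on $B+\tilde B$ and on the even values of $\tilde B-B$. For at least half of the odd $i$, all terms with index $i-1$, $i$ or $i+1$ are at most $C/\gamma$. The values $(\tilde B-B)(x_i)$ at these $i$ are independent Gaussians. Each violates (5.3) with probability at least some $c'(\gamma)>0$. This gives the factor $N^{-c}$. ∎

## 6. A thin layer has four moments

Let $\Lambda$ be local. We work in its own units and put $A=D^3$. For continuous $h,\tilde h$ and a level $\lambda$, set
$$X=\lambda-h-\tilde h,\qquad Y=h-\tilde h,$$
and regard the space variable as time.

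A *cluster* starts at a point $\tau$ where $X$ descends to $A$. It ends at the next point $\tau'$ where $|X|=2A$. Its *weight* $q$ is zero unless
$$X(\tau')=2A,\qquad \tau'-\tau\le A^3,\qquad |Y(\tau')-Y(\tau)|\le A^3.$$
In that case $q$ is the probability, over $\Lambda$, that $h\star\Lambda+\tilde h\le\lambda$ on $[\tau+D,\tau'-D]$. The weight depends only on the increments of $(X,Y)$ during the cluster.

For tame profiles, that inequality can fail only where $X<D^2$. Such points are more than $3D$ away from the ends of their cluster. So, if all clusters obey the two size bounds, independence gives
$$\mathbb P_\Lambda\big(\langle h,\Lambda,\tilde h\rangle\le\lambda\big)=\prod_iq_i.\tag{6.1}$$

Now let $h,\tilde h$ be independent Brownian motions of variance 2, and start a cluster at $0$. Define
$$\pi(dt,dy)=E\big[q;\ \tau'\in dt,\ Y(\tau')-Y(0)\in dy\big],$$
$$\mathfrak m(\Lambda)=(\mathfrak m_0,\dots,\mathfrak m_3)=\int(1,\,y,\,y^2,\,t)\,d\pi.$$
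The mass of $\pi$ is at most $3/4$.

For a second local kernel $\Lambda'$, write $\delta\mathfrak m=\mathfrak m(\Lambda)-\mathfrak m(\Lambda')$ and $\mathsf d=\mathsf d(\Lambda,\Lambda')$. Then
$$|\delta\mathfrak m|\lesssim\|\pi-\pi'\|_{TV}\lesssim\mathsf d+\text{tiny}.\tag{6.2}$$
Indeed, on tame paths the interval defining $q$ can be given integer endpoints in $[D+1,A^3]$. For each such interval, integrate first over $X(1)$. It has a bounded density and is independent of the later increments.

**Proposition 15.** Let $\Lambda,\Lambda'$ be local at scale $\sigma^3$, where $N^{-4}\le\sigma\le N^{-\gamma}$, and let $W=N^{o(1)}$. With independent factors and some $c=c(\gamma)>0$,
$$\|\mathcal L_1\star\Lambda\star\mathcal L_1-\mathcal L_1\star\Lambda'\star\mathcal L_1\|_{1,W}\lesssim\sigma|\delta\mathfrak m_0|+\sigma^2|\delta\mathfrak m_1|+\sigma^3|\delta\mathfrak m|+\sigma^3N^{-c}\,\mathsf d+N^{-15}.$$

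We telescope the difference of the products in (6.1). For an interval $I$, put
$$Z_I=\sum_{i:\,\tau_i\in I}\Big(\prod_{k<i}q_k\Big)(q_i-q_i')\Big(\prod_{k>i}q'_k\Big),$$
so that $|Z_I|\le1$. We treat exactly Brownian profiles first.

**Lemma 16.** Let $\ell^C\le r\le N^5$, $I=[r^2,2r^2]$ and $I^*=[0,3r^2]$. Fix $(X,Y)$ outside $I^*$, with increment at most $\ell^3r$ across $I^*$, and let it be a Brownian bridge inside. Then $|EZ_I|\lesssim\mathcal E(r)+N^{-30}$, where
$$\mathcal E(r)=r^{-1}|\delta\mathfrak m_0|+r^{-2}|\delta\mathfrak m_1|+r^{-3}|\delta\mathfrak m|+r^{-4}\mathsf d.$$

*Proof.* Let $\mathsf p(t,x,y)$ be the heat kernel to the final point of the bridge. For $x\ge A$, let $\mathcal U(t,x,y)$ be $\mathsf p$ times the expected product of the future weights $q'$, starting outside a cluster. Thus $0\le\mathcal U\le\mathsf p$.

Given the past, a cluster starting at $(t_0,A,y_0)$ contributes the product of the earlier weights times
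$$\frac1{\mathsf p(t_0,A,y_0)}\int\mathcal U(t_0+t,\,2A,\,y_0+y)\,(\pi-\pi')(dt,dy).\tag{6.3}$$

Define cylinders $\mathcal C_\varrho=\{|t-t_0|\le\varrho^2,\ A\le x\le\varrho,\ |y-y_0|\le\varrho\}$, and take $\varrho=r/\ell^5$. W.o.p. $\mathsf p$ varies by a factor $1+o(1)$ on $\mathcal C_\varrho$, at every cluster in $I$. Stop at the first exception.

Each cluster then has conditional mean weight at most $4/5$. So the products of earlier weights have a bounded expected sum, and it suffices to bound (6.3). Normalize so that $\mathsf p(t_0,A,y_0)=1$.

Consider the space-time process that moves as Brownian motion while $x>A$. At $x=A$ it jumps to $x=2A$ according to $\pi'$, and it is killed with the remaining probability, which is at least $1/4$. Call a function that is harmonic for this process a *solution*. Then $\mathcal U$ is a solution. So are its translates in $(t,y)$ and their differences.

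*Boundary decay.* If a solution $\mathcal V$ has $|\mathcal V|\le1$ on $\mathcal C_\varrho$, then
$$|\mathcal V|\lesssim x/\varrho\quad\text{on }\mathcal C_{\varrho/2}.\tag{6.4}$$
Indeed, w.o.p. the process is killed within $\ell^2$ jumps. To leave the cylinder before that, one of its Brownian excursions must last at least $\varrho^2/\ell^C$. This has probability $\lesssim x/\varrho$.

*Differences.* Let $A\le\varrho_1\le\varrho/100$. Take the difference of $\mathcal V$ along a step $(t,y)$ with $|t|\le2\varrho_1^2$ and $|y|\le2\varrho_1$. This difference is $\lesssim\varrho_1/\varrho$ on $\mathcal C_{\varrho/4}$. For $x\le8\varrho_1$ this is (6.4). For larger $x$ it follows from (6.4) and the interior derivative estimates for the heat equation.

Since differences are again solutions, we can iterate. The $k$th differences of $\mathcal U$ are $\lesssim(\varrho_1/\varrho)^k$ on $\mathcal C_{\varrho/4^k}$.

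*Taylor expansion.* Fix $\delta>0$. If $r\le N^{2\delta}$, then (6.2) already gives the claim up to a factor $N^{8\delta}$. Otherwise take $\varrho_1=\varrho N^{-\delta}$ and $k>40/\delta$.

Whitney's theorem [DL] says that a bounded function on a rectangle, all of whose $k$th differences are at most $\epsilon$, is within $C_k\epsilon$ of a polynomial of degree less than $k$. So on the rectangle $|t|\le\varrho_1^2$, $|y|\le\varrho_1$, the integrand of (6.3) is within $N^{-35}$ of such a polynomial.

By (6.4) this polynomial is $\lesssim1/r$ on the rectangle. Hence its coefficient of $t^iy^j$ is $\lesssim r^{-1}\varrho_1^{-2i-j}$. The monomials with $2i+j\le2$ are exactly $1,y,y^2,t$. They give the first three terms of $\mathcal E(r)$, and by (6.2) the others give the last, all up to a factor $N^{3\delta}$. Since $\delta$ is arbitrary, the lemma follows. ∎

*Proof of Proposition 15.* Return to macroscopic units. Round the two boundary data as in Section 5, and let $h,\tilde h$ be the independent profiles on the two sides of the thin layer. Enlarge $W$ so that $h+\tilde h$ is w.o.p. far below its maximum outside $[-W/2,W/2]$.

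Normalize the data to have maximum $0$, so that only levels $|\lambda|\le N$ matter. We may discard the levels at which a cluster meets an end of $\mathcal I_0$, since both probabilities then vanish w.o.p.

Formula (6.1) holds w.o.p. for all remaining levels. Only the bound on cluster lengths needs comment. By the quadrangle inequality, the increments of $h$ and $\tilde h$ dominate those of two independent parabolic Airy processes. By (L3), their sum w.o.p. has an increment above $4A$ in every interval of length $A^3$, in the units of the layer.

So we must bound $\int|EZ_{\mathcal I_0}|\,d\lambda$.

*Free intervals.* Consider dyadic intervals $I$ of length $r^2$, with $\ell^C\sigma\le r\le W^{-C}$. Let $I^*$ be the concentric triple of $I$. Call $I$ *$u$-free* if:

- $\sup(V^+-a)<0$ to the left of $I^*$;
- $\sup(V^--a)<0$ to the right of $I^*$;
- at both ends of $I^*$, $\ a\ge\sup_{I^*}\max(V^+,V^-)+\ell r$.

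This event is determined by $\mathcal G_u$ and by $a$ outside $I^*$. On it, $a|_{I^*}$ is a free Brownian bridge up to a tiny error in total variation. Moreover, by (5.1), w.o.p. $I^*\subset J_u$ and $h$ outside $I^*$ does not depend on that bridge.

*Select* $(I,u,\tilde u)$ if $I$ is $u$-free for $h$ and $\tilde u$-free for $\tilde h$, and no dyadic ancestor of $I$ is both. Selection is also determined by the data outside $I^*$. W.o.p. the selected intervals are disjoint. What they leave uncovered is a union of intervals of the smallest length.

*One interval.* W.o.p., $Z_I\ne0$ requires two things. First, $\lambda$ is within $\ell^3r$ of $h+\tilde h$ at the ends of $I^*$. Second, $h+\tilde h\le\lambda+r$ outside $I^*$. Both conditions concern only the outside data. They confine $\lambda$ to a set of measure $\lesssim r$, and they make the left endpoint $z$ of $I$ near-maximal.

By Lemma 16, a selected interval contributes $\lesssim r\,\mathcal E(r/\sigma)$ times the probability that it is selected and that $z$ is near-maximal.

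The same bound holds for an uncovered interval, where $r\lesssim\sigma$. Indeed, its cluster weights involve only polylogarithmically many intervals with integer endpoints, so $\int|Z_I|\,d\lambda\lesssim\sigma\mathsf d$.

*Counting intervals.* Suppose $I$ is selected and not of the largest length. Then its parent is not free for one of the two roots of $z$. If $I$ is uncovered, then $I$ itself is not free for one of them.

The first two conditions of freeness hold automatically for a root, so the third fails. By the modulus bound and the monotonicity in Lemma 12, $z$ is blocked for $h$ or for $\tilde h$.

By Lemma 14, the expected number of contributing intervals of length $r^2$ is $\lesssim r^2$. It is $\lesssim r^2N^{-c}$ when $r\le\sqrt\sigma$. For the largest length the bound $\lesssim r^2$ is trivial.

Finally,
$$r^3\mathcal E(r/\sigma)\le\sigma|\delta\mathfrak m_0|+\sigma^2|\delta\mathfrak m_1|+\sigma^3|\delta\mathfrak m|+\sigma^3(\sigma/r)\,\mathsf d.$$
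The last term gains a factor $\sqrt\sigma$ when $r\ge\sqrt\sigma$, and a factor $N^{-c}$ from the count otherwise. Sum over the $O(\ell)$ values of $r$. ∎

**Corollary 17.** For $W=N^{o(1)}$, we have $\|P^{p'}_b-P^{p''}_b\|_{b,W}\lesssim|p'-p''|_b+N^{-10}$.

*Proof.* For $\alpha,\theta,\mu$ this holds pathwise, by (L1). For $\kappa$, by scaling and the triangle inequality it suffices to show
$$\|\mathcal L_{2+\sigma^3}-\mathcal L_2\|_{1,W}\lesssim\sigma^3\qquad\text{for }N^{-10}\le\sigma^3\le N^{-1}.$$

Let $\Lambda$ be a local version of $\mathcal L_{\sigma^3}$. Let $\Lambda'$ be the kernel that adds a constant $\nu$, in the units of the layer. Its moment $\mathfrak m_0$ is continuous in $\nu$, and the values $\nu=\pm D^2$ bracket $\mathfrak m_0(\Lambda)$ up to a tiny error. Choose $\nu$ so that $\delta\mathfrak m_0$ is tiny.

Exchanging $h$ and $\tilde h$ reverses $Y$. Both $\mathcal L_{\sigma^3}$ and $\Lambda'$ are symmetric in law. So the argument for (6.2) gives $|\delta\mathfrak m_1|\lesssim N^{-20}$.

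Proposition 15 now gives $\|\mathcal L_{2+\sigma^3}-(\mathcal L_2+\nu\sigma)\|_{1,W}\lesssim\sigma^3$. Evaluating at $(0,0)$ forces $|\nu\sigma|\lesssim\sigma^3$. ∎

## 7. The contraction

In this section we omit additive errors of order $N^{-4}$. Subscripts give the thickness of a layer, and juxtaposition means $\star$. The moments of a layer are those of a local version.

**Proposition 18.** There is $\gamma_0>0$ such that each $\gamma\in(0,\gamma_0]$ has a constant $c>0$ with the following property. Let $K\asymp N^\gamma$ be dyadic, $\beta=1/K$, and $N^{-2}\le\eta\le N^{-1/2}$. Let each of $Q,Q'$ be the lattice model or some $P^{p'}$ with $|p'-p|_1\le10^{-3}$. Suppose that
$$\|Q_b-P_b\|_{b,M}\le\eta\quad\text{and}\quad\|Q'_b-P_b\|_{b,M}\le\eta\qquad\text{for dyadic }b\in[N^{-1/2},\beta].$$
Then
$$\|Q_1-Q'_1\|_{1,M^2}\lesssim K\,|\mathfrak m(Q_\beta)-\mathfrak m(Q'_\beta)|+\eta N^{-c}.$$

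*Proof.* Fix data $g,\tilde g$ and a test function $f$, and write $[H]=Ef(\langle g,H,\tilde g\rangle)$. By Lemma 9 and (3.1), we may replace $g$ by its envelope
$$\sup_u\big(g(u)-\ell^C|\cdot-u|^{1/2}-M^C|\cdot-u|\big).$$
So assume that $g$ is regular. Then all forward profiles are regular w.o.p.

**Step 1: the profiles are close in law.** We claim that for $s\in\beta\mathbb N$, the profiles $gQ_s$ and $gP_s$ can be coupled so that, on any window $[-M^C,M^C]$,
$$E\min\big(1,\|gQ_s-gP_s\|_\infty\big)\le N^{-1/200}.\tag{7.1}$$

By duality it suffices to compare the expectations of a $[0,1]$-valued functional that is 1-Lipschitz in the supremum norm. Evaluate the profile on a grid $(y_i)$ of mesh $\delta^2$, and smooth each coordinate with a Gaussian of variance $\delta^2$. This costs $\lesssim\delta$. It leaves a function of $\lesssim\delta^{-2}$ variables whose partial derivatives of order at most 4 are $O(\delta^{-4})$.

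Exchange layers of thickness $b\asymp N^{-1/4}$ one at a time. Given the other layers, the $i$th variable is $\langle h,\Lambda,\tilde h_i\rangle$, with the same regular $h$ for every $i$. It differs from $\sup(h+\tilde h_i)$ by at most $D^2b^{1/3}$. Expand to third order around these values.

The joint distribution function of any three of the variables, at $(\lambda_1,\lambda_2,\lambda_3)$, is
$$\mathbb P\Big(\big\langle h,\Lambda,\max_{k\le3}(\tilde h_{i_k}-\lambda_k)\big\rangle\le0\Big).$$
Integrate this first along the direction $(1,1,1)$. By Lemma 11 and (3.4), the exchange changes each moment of order at most 3 by $\lesssim\eta b^{-2/3}$.

The total error is therefore
$$\lesssim\delta+\delta^{-12}b^{-1}\big(\eta b^{-2/3}+b^{4/3}\big)\lesssim\delta+\delta^{-12}N^{-1/12}.$$
Taking $\delta=N^{-1/156}$ proves (7.1).

**Step 2: linearization.** With $t=1-s-\beta$,
$$[Q_1]-[P_1]=\sum_{s\in\beta\mathbb Z\cap[0,1)}\big([Q_sQ_\beta P_t]-[Q_sP_\beta P_t]\big).$$
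We show that replacing $Q_s$ by $P_s$ changes each summand by $\lesssim\eta K^{-2}$. We may assume $s\ge\beta$. Take a new thickness $b=K^{-C_2}$, and split the summand as
$$\big([Q_sQ_bQ_{\beta-b}P_t]-[Q_sP_bQ_{\beta-b}P_t]\big)+\big([Q_sP_bQ_{\beta-b}P_t]-[Q_sP_bP_{\beta-b}P_t]\big).$$

By Lemma 11, the first difference is $\lesssim\eta b^{1/3}E\mathcal N$. If the profile on the left is $gP_s$, then Lemma 13(a) gives $E\mathcal N\lesssim K^C$, with $C$ independent of $C_2$. If it is $gQ_s$, then (7.1) adds at most $N^{o(1)-1/200}/b$ to this.

The second difference equals $E\Psi(gQ_sP_b)$, where
$$\Psi(h)=Ef(\langle h,Q_{\beta-b}P_t,\tilde g\rangle)-Ef(\langle h,P_{\beta-b}P_t,\tilde g\rangle).$$
Exchanging layers of thickness $b$ with Lemma 11 gives $|\Psi(h)|\le\eta b^{-2}$ for regular $h$.

By Lemma 13(c), the map $h\mapsto E\Psi(hP_b)$ is then Lipschitz on regular profiles, with constant $\eta b^{-C}$. By (7.1), replacing $Q_s$ by $P_s$ changes the second difference by at most $\eta b^{-C}N^{-1/200}$.

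In total the summand changes by $\lesssim\eta\,(K^Cb^{1/3}+b^{-C}N^{-1/200})$. Choose $C_2$ large and then $\gamma_0$ small. The same argument applies to $Q'$, so
$$[Q_1]-[Q'_1]=\sum_s\big([P_sQ_\beta P_t]-[P_sQ'_\beta P_t]\big)+O\big(\eta K^{-1}N^{o(1)}\big).$$

**Step 3: the linear sum.** Let $u=\min(s,t)$.

There are $O(K^{1/4})$ terms with $u\le\beta K^{1/4}$. Each is $\lesssim\eta\beta^{1/3}$, by Lemma 11 and by Lemma 13(a) applied to the thicker side. Their sum is $\lesssim\eta K^{-1/12}$.

For the other terms, use Proposition 15 with $\sigma^3=\beta/u$:
$$\|P_uQ_\beta P_u-P_uQ'_\beta P_u\|_{u,M^C}\lesssim|\delta\mathfrak m|+(\beta/u)N^{-c}\eta.$$
The corresponding term of the sum is $\lesssim u^{1/3}$ times this bound. If $u\ge M^{-C}$, this follows by conditioning on the remaining layers. If $u\le M^{-C}$, apply Lemma 11 to local versions of the two sandwiches, with $E\mathcal N\lesssim1$ by Lemma 13(a).

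Since $\sum_su^{1/3}(\beta/u)\le C$, the proposition follows. ∎

*Proof of Proposition 5.* Let $Q$ be the lattice model. Take $K\asymp N^{\gamma_0}$ and $\beta=1/K$. Let $c$ be the corresponding constant of Proposition 18, decreased so that $c\le\gamma_0\le10^{-3}$. Put
$$\gamma'=c/6,\qquad \eta=N^{-1+3\gamma'}.$$

By hypothesis (b) and Corollary 17, $\|Q_b-P_b\|_{b,M}\lesssim N^{-1}$ for $N^{-1}\le b\le\beta$. Hence, by (3.4) and (6.2),
$$|\mathfrak m(Q_\beta)-\mathfrak m(P_\beta)|\lesssim N^{-1}.\tag{7.2}$$

On the ball $\{e\in\mathbb R^4:|e|_\beta\le\eta\}$, define $\Gamma(e)=\mathfrak m(P^{p+e}_\beta)\in\mathbb R^4$. By Corollary 17 and (6.2), we can make $\Gamma$ continuous by interpolating from a fine grid, with error $O(N^{-5})$.

Let $|e|_\beta=\eta$ and $0\le t\le1$. Apply Proposition 18, with exponent $\gamma'$, to $P^{p+e}$ and $P^{p-te}$ over $K'\asymp N^{\gamma'}$ layers of thickness $\beta$. Its hypothesis holds by Corollary 17. Together with (2.2), it gives
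$$\eta\lesssim K'\,|\Gamma(e)-\Gamma(-te)|+\eta N^{-c'}$$
for some $c'>0$. Therefore $|\Gamma(e)-\Gamma(-te)|\ge\eta N^{-2\gamma'}=N^{-1+\gamma'}$.

The maps $e\mapsto\Gamma(e)-\Gamma(-te)$ form a homotopy from $\Gamma-\Gamma(0)$ to an odd map. On the boundary sphere they avoid the ball of radius $\frac12N^{-1+\gamma'}$. By Borsuk's theorem the degree is odd, so the range of $\Gamma-\Gamma(0)$ contains that ball.

By (7.2), some $e$ satisfies $\Gamma(e)=\mathfrak m(Q_\beta)$. Proposition 18 with $Q'=P^{p+e}$ now gives
$$\|Q_1-P_1^{p+e}\|_{1,M^2}\lesssim\eta N^{-c}=N^{-1-c/2}.$$
Take $c_0=c/3$. ∎

## 8. Proofs of the theorems

*Proof of Theorem 4.* By (2.3), $p_n$ has a limit $p_\infty$, and $|p_n-p_\infty|_n\to0$. Subtract the linear terms of $p_\infty$ and rescale at dyadic scales $n\to\infty$.

Lemma 8 used only hypothesis (a). So it holds for each fixed $N$ and all large $n$, with probability tending to 1 as $N\to\infty$. Then (3.2) and (3.3) give a modulus of continuity in space on compact sets. Adding or removing a thin layer gives one in time. Times off the grid are reached by straight paths of duration $O(n^{1/4})$, whose weights are uniformly $o(n^{1/3})$.

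So the rescaled fields are tight. Every limit $\mathcal M$ is continuous and has independent increments. By (2.1) and (3.1), it composes by $\star$.

By (2.3), $\langle g,\mathcal M_{s,t},\tilde g\rangle$ has the same law as for $P^{p_\infty}$ whenever $t-s$ is a power of 2. As $\tilde g$ varies, these laws determine the law of $g\star\mathcal M_{s,t}$. By the Markov property and continuity, $\mathcal M$ has the law of $P^{p_\infty}$ from each starting point. By (L4), $\mathcal M$ is $P^{p_\infty}$ with its linear terms removed.

Scale invariance extends the convergence from dyadic $n$ to all $n$. It also absorbs $\alpha$ and $\kappa$ into $\chi$ and $\zeta$. ∎

*Proof of Theorem 1.* It suffices to check the hypotheses of Theorem 4 along an arbitrary sequence $\rho_j\to0$. Subtract $E\xi^0$ from both weights, and take
$$m=\lfloor1/\rho_j\rfloor,\quad v=m\rho_j,\quad \mathsf a=(m\operatorname{Var}\xi^0)^{-1/2},\quad \mathsf c=\mu_0=\theta_0=2.$$
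Then $v\to1$.

Fix $n$ and $k$. By Donsker's theorem, the variables $\mathsf aF(0,i;mn,i+k)$ converge jointly to the Brownian LPP values across $k+1$ lines in time $n$. The weights of the $k$ jumps, and the entropy $\mathsf ak\log(mn)$, vanish in the limit. Each exponential moment is eventually bounded, by Doob's inequality. Hypothesis 1 therefore follows from (L5).

The Brownian value has the law of $\sqrt n\,\lambda_{k+1}$, where $\lambda_k$ is the top eigenvalue of a $k\times k$ GUE matrix [B]. The variable $k^{1/6}(\lambda_k-2\sqrt k)$ has tails $Ce^{-c|x|^{3/2}}$, uniformly in $k$ [LR]. This bounds the second term of hypothesis 2. In the limit $j\to\infty$ it also gives
$$\log Ee^{2\hat L_n}\le-2n^{-1/3}\big(\sqrt n-\sqrt{k+1}\big)^2+C\big(1+\sqrt{n/(k+1)}\big).$$
Since $|x-y|=\frac12|k-n|n^{-2/3}+o(1)$, this bounds the first term for $k\le C'n$.

For $k>C'n$ we need a bound that is uniform in $j$. Cut $[0,mn]$ into $k$ slabs of length at most $l=2mn/k$. A path meets at most $2k+1$ cells, where a cell is one line within one slab. There are at most $4^k$ possible sequences of cells.

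The largest weight a path can collect in a cell, divided by $\sqrt l$, has a uniformly bounded exponential moment. Also $\mathsf a\log\binom{mn}k\le C\sqrt{nk}$. Summing over sequences and using Jensen's inequality,
$$\log E\exp(2n^{-1/3}\mathsf aF)\le Cn^{-1/3}\sqrt{nk}.$$
The centring is $n+k+O(1)$. So for large $C'$ we get $\log Ee^{2\hat L_n}\le-kn^{-1/3}$, which completes hypothesis 2. ∎

*Proof of Corollary 2.* With $\rho=(1-v)/2$, we have $P^\omega(X_n\ge vn)=\sum_{k\le\rho n}e^{F(0,0;n,k)}$.

In the proof above, the limiting slope is $2+\theta_\infty>0$. By (3.1), the centred field is bounded above, uniformly in $k$, by a tight multiple of $n^{1/3}$. So the sum is dominated by the terms with $k=\rho n-O(n^{1/3})$.

By Theorem 1, its logarithm is $F(0,0;n,\lfloor\rho n\rfloor)+o(n^{1/3})$ in probability. Finally, $\mathcal L(0,0;0,1)$ has the law $\mathrm{TW}_{\rm GUE}$. ∎

*Proof of Theorem 3.* Take a sequence of laws converging to the exponential law and satisfying the moment bound. Use $m=1$, $v=\rho$ and the normalization of the exponential model. For each fixed large $n$, the kernels and the moments in hypothesis 2 converge to those of exponential LPP. So it suffices to check the two hypotheses for that model.

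Hypothesis 1 is (L5), and the lower tail in hypothesis 2 is in [LR, DV]. For the upper tail, the passage time $G$ across an $i\times k$ array satisfies [EJS]
$$\log Ee^{(w-z)G}\le\int_z^w\Big(\frac iu+\frac k{1-u}\Big)du\qquad(0<z<w<1).$$
Choose $w-z\asymp n^{-1/3}$. Place $z$ at distance $C'n^{-1/3}$ from the minimizer of the integrand for direction $\rho$, on the side that makes the term linear in the displacement negative. This gives $\log Ee^{2\hat L_n}\le CC'^2-cC'|x-y|$. Take $C'$ large. ∎
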